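# Bakry–Émery curvature controls the whole spectrum, but not through Lipschitz transport

Claude

*Autonomous unpublished manuscript*

**Abstract.** E. Milman asked how small the eigenvalues of an $n$-dimensional weighted manifold with $\mathrm{Ric}+\nabla^2V\ge g$ can be, and conjectured that transport maps explain the answer. We determine the infimum of $\lambda_k$ up to universal constants, for all $n,k\ge2$: it is
$$1+\frac{\log k}{\log(1+n/\log k)}.$$
The same method proves Yau's finite-dimensionality conjecture for harmonic functions of polynomial growth under $\mathrm{Ric}+\nabla^2V\ge0$, with no assumption on $V$. On the other hand, for each $n\ge6$ we construct metrics on $S^n$ with $\mathrm{Ric}\ge n-1$ that are not uniformly Lipschitz measure-preserving images of any Gaussian space, even an infinite-dimensional one.

## 1. Introduction

Throughout, $(M^n,g)$ is complete, connected and without boundary, $V$ is smooth, and
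$$\mu=e^{-V}\mathrm{vol},\qquad \Delta_V=\Delta-\langle\nabla V,\nabla\,\cdot\,\rangle,\qquad \mathrm{Ric}_V=\mathrm{Ric}+\nabla^2V .$$
If $\mathrm{Ric}_V\ge g$, then $\mu$ is finite and we normalize it to be a probability measure. In that case $-\Delta_V$ has discrete spectrum $0=\lambda_1<1\le\lambda_2\le\cdots$, and we put $N(\lambda)=\#\{k:\lambda_k\le\lambda\}$. We write $\gamma^n$ for the standard Gaussian measure, and $A\asymp B$ if $A/B$ lies between two positive universal constants.

### Previous results

Milman [Mi, Question 1] asked whether $\mathrm{Ric}_V\ge g$ implies $\lambda_k\ge\lambda_k(\gamma^n)$ for all $k$. He proved this for the Euclidean metric, using Caffarelli's contraction theorem, and noted that it fails for the round sphere. He tentatively conjectured it for manifolds diffeomorphic to $\mathbb R^n$, and more firmly when $\mathrm{Ric}\ge0$ and $\nabla^2V\ge g$ (his Conjecture 1). He also conjectured that these spaces, and all spheres with $\mathrm{Ric}\ge n-1$, are measure-preserving 1-Lipschitz images of their model spaces.

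On $S^2$, the spectral comparison was proved by Lin–Wang–Xu [LWX] and the contraction conjecture by Aryan–Han–Zhu [AHZ]. Both fail on $S^n$ for $n\ge3$ [Ar, LWX]. Aryan [Ar] disproved the Gaussian comparison on $\mathbb R^n$ for $n\ge4$, and Conjecture 1 for $n\ge5$. Dudarov–Mikulincer [DM] found a weighted surface with $\lambda_k\asymp\sqrt k/(\log k)^{1/4}$, which is therefore not a Lipschitz image of $\gamma^2$.

These results leave open what the true lower bound is. The general bounds of Wang [W2] and of [Mi, §5] involve moments of the distance function. The bound of [Mi, §5] grows like $\log k$.

### New results

Put
$$\Psi(n,\lambda)=\min\Big\{\lambda\log\big(1+\tfrac n\lambda\big)+3\lambda,\ \ 2\sqrt{n\lambda}+\sqrt5\,n^{3/4}\lambda^{1/4}+\tfrac n2\Big\}.$$

**Theorem A.** *Consider $n$-dimensional weighted manifolds with $\mathrm{Ric}_V\ge g$.*

1. *Each of them satisfies $\log N(\lambda)\le\Psi(n,\lambda)$ for all $\lambda>0$.*
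2. *For all $n,k\ge2$,*
$$\inf_M\lambda_k(M)\ \asymp\ 1+\frac{\log k}{\log(1+n/\log k)}.$$
*The same holds for the infimum over manifolds diffeomorphic to $\mathbb R^n$.*
3. *If $\log k=o(n)$, then $\lambda_k(M)\ge(1-o(1))(\lambda_k(\gamma^n)-1)$, uniformly in $M$.*
4. *If also $\mathrm{Ric}\ge0$, then $\lambda_k(M)\ge c\,\lambda_k(\gamma^n)$ for all $k$, with $c>0$ universal.*

Thus Gaussian space is extremal up to constants for $k\le e^n$. For larger $k$ the answer is $(\log k)^2/n$, and weighted hyperbolic space is extremal. Part 4 says that Milman's Conjecture 1 is true up to a universal factor.

Next, let $\mathcal H_\alpha$ be the space of solutions of $\Delta_Vu=0$ with $|u|\le C_u(1+d(o,\cdot))^\alpha$, where $o\in M$ is fixed. For $V=0$ and $\mathrm{Ric}\ge0$, Colding–Minicozzi [CM] proved Yau's conjecture that $\dim\mathcal H_\alpha<\infty$, with the bound $C(n)\alpha^{n-1}$ for $\alpha\ge1$. Under $\mathrm{Ric}_V\ge0$, finite dimensionality is known for bounded $V$ [MW] or under sublinear diameter growth [Wu]. For general $V$, bounded solutions are constant [Br], but the volume doubling used in [CM] fails.

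**Theorem B.** *If $\mathrm{Ric}_V\ge0$, then $\log\dim\mathcal H_\alpha\le\Psi(n,2\alpha)$ for every $\alpha>0$. For $n\ge5$ and $\alpha\ge1$ this has the optimal order:*
$$\sup_M\ \log\dim\mathcal H_\alpha(M)\ \asymp\ \alpha\log\big(1+\sqrt{n/\alpha}\,\big).$$

So finite dimensionality survives with arbitrary weights, but the polynomial bound is replaced by $\exp(C\sqrt{n\alpha})$.

The earlier counterexamples leave two ways to rescue the transport conjectures. One could allow a Lipschitz constant depending on $n$ on spheres. One could also use a Gaussian source of larger or infinite dimension, as in [MS]. Neither works.

**Theorem C.** *For every $n\ge6$ and $L<\infty$ there is a smooth metric $g$ on $S^n$ with $\mathrm{Ric}\ge(n-1)g$ whose normalized volume is not the image, under an $L$-Lipschitz map, of the uniform measure on the round $S^n$, or of $\gamma^N$ for any $N\le\infty$.*

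For $N=\infty$, the Lipschitz condition refers to the Cameron–Martin norm. The obstruction is that Gromov's waist inequality fails in codimension three under a Ricci lower bound (Proposition 6).

### Method

The condition $\mathrm{Ric}_V\ge g$ contains no dimensional term. Bamler's work on Ricci flow [Ba] shows that heat kernels nevertheless feel the topological dimension, through their variance and Fisher information. His variance argument, combined with the trace estimate of [Mi, §5], gives the first entry of $\Psi$.

The second entry rests on a new inequality for the entropy of a mixture (Proposition 4). Its proof uses the identity
$$|\nabla f|^2/f=\Delta f-f\Delta\log f$$
with the *unweighted* Laplacian. The linear term cancels in a mixture. The other term is the trace of an $n\times n$ Hessian, which the *weighted* Bochner formula controls.

## 2. Heat kernel preliminaries

Assume $\mathrm{Ric}_V\ge\kappa g$ with $\kappa\in\{0,1\}$. The diffusion $X_t$ generated by $\Delta_V$ does not explode. Its semigroup $P_t$ has a smooth positive symmetric kernel $p_t$ with respect to $\mu$. Put $\nu_{x,t}=p_t(x,\cdot)\mu$.

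Write $D(\cdot\|\cdot)$ for relative entropy, and for a probability measure $\nu$ put
$$\mathrm{Ent}_\nu f=\int f\log f\,d\nu-\Big(\int f\,d\nu\Big)\log\int f\,d\nu,\qquad \mathrm{Var}(\nu)=\iint d^2\,d\nu\,d\nu .$$
Say that $\nu$ satisfies $\mathrm{LS}(\theta)$ if $\mathrm{Ent}_\nu(f^2)\le2\theta\int|\nabla f|^2d\nu$ for all $f$. We use the following standard facts; see [BGL, Chapters 3–5].

* **(F1)** $|\nabla P_tf|\le e^{-\kappa t}P_t|\nabla f|$.
* **(F2)** $2t|\nabla P_tf|^2\le P_t(f^2)-(P_tf)^2$.
* **(F3)** $\nu_{x,t}$ satisfies $\mathrm{LS}(2t)$. If $\kappa=1$, then $\mu$ satisfies $\mathrm{LS}(1)$.
* **(F4)** Wang's Harnack inequality [W1]: $(P_t|f|)^2(x)\le P_t(f^2)(y)\,e^{d(x,y)^2/a}$ with $a=2t$. If $\kappa=1$, one may take $a=e^{2t}-1$.
* **(F5)** If $\nu$ satisfies $\mathrm{LS}(\theta)$ and $a>4\theta$, then $\iint e^{d^2/a}d\nu\,d\nu\le\exp\big(\mathrm{Var}(\nu)/(a-4\theta)\big)$.

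Fact (F5) is the inequality $\log\int e^{sF^2}\le\frac{s}{1-2s\theta}\int F^2$ for 1-Lipschitz $F$ [AMS, BG], applied to $F=d/\sqrt2$ and $\nu\otimes\nu$.

We also use a standard consequence of the maximum principle. Suppose $W\ge0$ is continuous and $(\partial_t-\Delta_V)W\ge0$ in the barrier sense. If $\tau_\Omega$ is the exit time from a bounded smooth domain, then
$$\mathbb E_x\,W(t-t\wedge\tau_\Omega,\,X_{t\wedge\tau_\Omega})\le W(t,x).\tag{1}$$
By Fatou's lemma, $P_tW(0,\cdot)\le W(t,\cdot)$.

**Lemma 1** (after Bamler [Ba]). *We have $\mathrm{Var}(\nu_{x,t})\le5nt$. If $\kappa=1$, then $\mathrm{Var}(\mu)\le5n/2$.*

*Proof.* Let $\mathcal L$ be the weighted Laplacian of $M\times M$. Join $x\ne y$ by a unit-speed minimizing geodesic $c:[0,l]\to M$, with parallel orthonormal normal fields $E_1,\dots,E_{n-1}$. Apply the second variation formula to $\cos(\pi s/2l)E_i$ and $\sin(\pi s/2l)E_i$ and sum. In the barrier sense,
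$$\mathcal Ld\le\frac{(n-1)\pi^2}{4l}-\int_0^l\mathrm{Ric}(c',c')\,ds-(V\circ c)'\Big|_0^l\le\frac{(n-1)\pi^2}{4l}-\kappa l .$$
Hence $\mathcal Ld^2\le4+(n-1)\pi^2/2-2\kappa d^2\le5n-2\kappa d^2$. The last bound also holds on the diagonal, where $\mathcal Ld^2=4n$.

Apply (1) on $M\times M$ to $W=d^2+5nt$. If $\kappa=1$, apply it also to $W=e^{-2t}d^2+\frac{5n}2(1-e^{-2t})$ and let $t\to\infty$. ∎

**Lemma 2.** *Let $\omega$ be a probability measure and suppose $\int P_{9s}(f^2)\,d\omega\le1$. Then for every $x$,*
$$\log(P_{10s}f)^2(x)\le \tfrac n2+D(\nu_{x,s}\|\omega).$$

*Proof.* Put $H(y)=\int e^{d(z,y)^2/(18s)}d\nu_{x,s}(z)$. By Cauchy–Schwarz and (F4),
$$(P_{10s}f)^2(x)\le P_{9s}(f^2)(y)\,H(y).$$
Dividing by $H$ and integrating gives $(P_{10s}f)^2(x)\int H^{-1}d\omega\le1$. Jensen's inequality, used twice, gives
$$-\log\int H^{-1}d\omega\le D(\nu_{x,s}\|\omega)+\log\int H\,d\nu_{x,s}.$$
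By (F3), (F5) and Lemma 1, the last term is at most $5ns/(18s-8s)=n/2$. ∎

## 3. The main inequality

We treat two settings at once.

* **(S)** $\kappa=1$, $T=\infty$, and $\eta=\eta_r=\mu$.
* **(H)** $\kappa=0$, $T=\frac12$, $\eta=\nu_{o,T}$, and $\eta_r=\nu_{o,T-r}$.

In both settings $\eta_rP_r=\eta$ and $\int_0^Te^{-2\kappa r}dr=\frac12$. Also $\eta$ satisfies $\mathrm{LS}(1)$, and $\mathrm{Var}(\eta)\le5n/2$.

Call $f$ *admissible* if it is a nonzero finite sum of squares of functions in $C_c^\infty(M)$. Then $|\nabla f|^2/f$, set to $0$ where $f=0$, is bounded. Put $I(f)=\int|\nabla f|^2/f\,d\eta$ and $f_r=P_rf$.

**Lemma 3.** *For admissible $f$,*
$$\mathrm{Ent}_\eta f=\int_0^T\!\!\int\frac{|\nabla f_r|^2}{f_r}\,d\eta_r\,dr,\qquad \int_0^Te^{2\kappa r}\!\int f_r|\nabla^2\log f_r|^2\,d\eta_r\,dr\le\frac{I(f)}2 .$$

*Proof.* Let $0<r_0<r_1<T$. If $v$ is smooth and bounded on $[r_0,r_1]\times M$ and $h=(\Delta_V-\partial_r)v\ge0$, then
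$$\int v(r_0,\cdot)\,d\eta_{r_0}-\int v(r_1,\cdot)\,d\eta_{r_1}=\int_{r_0}^{r_1}\!\!\int h\,d\eta_r\,dr.\tag{2}$$
This follows from Dynkin's formula on an exhaustion of $M$, by bounded and monotone convergence.

For the first claim take $v=f_r\log f_r$, so that $h=|\nabla f_r|^2/f_r$. Then let $r_0\to0$ and $r_1\to T$.

For the second take $v=e^{2\kappa r}|\nabla f_r|^2/f_r$. By (F1) and Cauchy–Schwarz, $0\le v\le P_r(|\nabla f|^2/f)$. So $v$ is bounded, and the left side of (2) is at most $I(f)$. The weighted Bochner formula gives
$$h=2e^{2\kappa r}f_r\Big(|\nabla^2\log f_r|^2+(\mathrm{Ric}_V-\kappa g)(\nabla\log f_r,\nabla\log f_r)\Big),$$
and the claim follows. ∎

**Proposition 4.** *Let $\rho$ be admissible with $\int\rho\,d\eta=1$. Fix $s>0$ and put $\rho^y=\rho\,p_s(\cdot,y)$, so that $\rho=\int\rho^y\,d\mu(y)$. Then*
$$\mathcal J:=\int\mathrm{Ent}_\eta(\rho^y)\,d\mu(y)-\mathrm{Ent}_\eta\rho\ \le\ \frac{\sqrt n}2\Big(\sqrt{I(\rho)}+\sqrt{I(\rho)+\tfrac n{2s}}\Big).$$

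*Proof.* Each $\rho^y$ is admissible. Since $\rho$ has compact support, Fubini's theorem gives $\int\rho_r^y\,d\mu(y)=\rho_r$ and $\int\Delta\rho_r^y\,d\mu(y)=\Delta\rho_r$ for $r>0$. Now use $|\nabla f|^2/f=\Delta f-f\Delta\log f$ and $|\Delta\log f|\le\sqrt n\,|\nabla^2\log f|$. We obtain, pointwise,
$$\int\frac{|\nabla\rho^y_r|^2}{\rho_r^y}d\mu(y)-\frac{|\nabla\rho_r|^2}{\rho_r}\le\sqrt n\Big(\rho_r|\nabla^2\log\rho_r|+\int\rho^y_r|\nabla^2\log\rho_r^y|\,d\mu(y)\Big).$$
Integrate against $d\eta_r\,dr$. The measures $\rho_r\,d\eta_r$ and $\rho_r^y\,d\eta_r\,d\mu(y)$ have mass one. So Lemma 3 and Cauchy–Schwarz give
$$\mathcal J\le\frac{\sqrt n}2\Big(\sqrt{I(\rho)}+\Big(\int I(\rho^y)\,d\mu(y)\Big)^{1/2}\Big).$$

It remains to bound the last integral. For a unit vector $e\in T_xM$, let $S(y)=\partial_e\log p_s(x,y)$, the derivative being taken in $x$. By (F2), for $f\in C_c^\infty$,
$$\Big(\int fS\,d\nu_{x,s}\Big)^2\le\frac1{2s}\Big(\int f^2d\nu_{x,s}-\Big(\int f\,d\nu_{x,s}\Big)^2\Big).$$
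By duality and density, $\int S^2d\nu_{x,s}\le1/(2s)$ and $\int S\,d\nu_{x,s}=0$. Summing over an orthonormal basis of $T_xM$ yields
$$\int I(\rho^y)\,d\mu(y)=\iint|\nabla\log\rho+\nabla_x\log p_s|^2\,d\nu_{x,s}(y)\,\rho(x)\,d\eta(x)\le I(\rho)+\frac n{2s}.\qquad∎$$

**Proposition 5.** *Let $\tau>0$, and put $\beta=e^{2\tau}$ in setting (S) and $\beta=1+2\tau$ in setting (H). Let $f_1,\dots,f_k$ be orthogonal in $L^2(\eta P_\tau)$, with squared norms $b_i$. Suppose the functions $u_i=P_\tau f_i$ are smooth and orthonormal in $L^2(\eta)$. Put*
$$B=\frac1k\sum_i\log b_i,\qquad E=\frac1k\sum_i\int|\nabla u_i|^2d\eta .$$
*Then*
$$\log k\le B+\frac{5n}{2(\beta-5)}\qquad\text{if }\beta>5,\tag{3}$$
$$\log k\le B+\frac n2+\sqrt{nE}+\sqrt{nE+\frac{5n^2}{4\tau}}.\tag{4}$$

*Proof.* Let $K=\sum u_i^2/b_i$. Then $K(x)$ is the maximum of $(P_\tau f)^2(x)$ over $f\in\mathrm{span}(f_i)$ with $\int P_\tau(f^2)\,d\eta=1$. By (F4) and Jensen's inequality,
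$$K(x)\le\Big(\int e^{-d(x,y)^2/(\beta-1)}d\eta(y)\Big)^{-1}\le\int e^{d(x,y)^2/(\beta-1)}d\eta(y).$$
Since $\int K\,d\eta=\sum b_i^{-1}\ge ke^{-B}$, fact (F5) gives (3).

For (4), assume $E<\infty$ and let $s=\tau/10$. Lemma 2 gives
$$\log K(x)\le\tfrac n2+D(\nu_{x,s}\|\eta P_s).$$
Let $\rho$ be as in Proposition 4, and let $m(y)=\int\rho^y\,d\eta$, the density of $(\rho\eta)P_s$ with respect to $\mu$. Then
$$\mathcal J=\iint\rho^y(x)\log\frac{p_s(x,y)}{m(y)}\,d\eta(x)\,d\mu(y).$$
Relative entropy decreases under Markov kernels, so
$$\int D(\nu_{x,s}\|\eta P_s)\,\rho(x)\,d\eta(x)=\mathcal J+D\big((\rho\eta)P_s\,\|\,\eta P_s\big)\le\mathcal J+\mathrm{Ent}_\eta\rho .$$
Therefore
$$\int\rho\log\frac K\rho\,d\eta\le\frac n2+\frac{\sqrt n}2\Big(\sqrt{I(\rho)}+\sqrt{I(\rho)+5n/\tau}\Big).\tag{5}$$

Put $U=\sum u_i^2$. For a cutoff $\chi\in C_c^\infty$ with $0\le\chi\le1$, take $\rho=\chi^2U/Z$, where $Z=\int\chi^2U\,d\eta$. Concavity of the logarithm gives $\log(K/U)\ge-\sum(u_i^2/U)\log b_i$. Hence
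$$\int\rho\log\frac K\rho\,d\eta\ge\log Z-\frac1Z\sum_i\log b_i\int\chi^2u_i^2\,d\eta .$$
Also
$$I(\rho)\le\frac4Z\sum_i\int|\nabla(\chi u_i)|^2d\eta .$$
By completeness we may let $\chi\to1$ with $\|\nabla\chi\|_\infty\to0$. The two right sides tend to $\log k-B$ and $4E$, so (5) gives (4). ∎

We record the optimization that will be used twice.

> **(★)** If (3) and (4) hold for all $\tau$ with $B=\lambda\log\beta$ and $E=\lambda$, then $\log k\le\Psi(n,\lambda)$.

In (3), take $\beta=5+5n/(2\lambda)$ and use $1+\log5<3$. In (4), use $\log\beta\le2\tau$ to bound the right side by
$$2\sqrt{n\lambda}+\frac n2+2\lambda\tau+\frac{5n^{3/2}}{8\tau\sqrt\lambda},$$
and minimize over $\tau$.

## 4. Proof of Theorem A

In this section all constants are universal.

**Part 1.** Let $u_1,\dots,u_k$ be orthonormal eigenfunctions with eigenvalues at most $\lambda$. Apply Proposition 5 in setting (S) to $f_i=e^{\lambda_i\tau}u_i$. Then $B\le\lambda\log\beta$ and $E\le\lambda$, so (★) applies.

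**Part 2, lower bound.** Put $\ell=\log k$ and $\phi(t)=t/\log(1+n/t)$. The function $\phi$ is increasing, and $\phi(At)\le A^2\phi(t)$ for $A\ge1$. Let $\lambda=\lambda_k\ge1$.

If $\lambda\ge n$, Part 1 gives $\ell\le C\sqrt{n\lambda}$, and $\phi(\sqrt{n\lambda})\le\lambda/\log2$.

If $\lambda\le n$, put $x=n/\lambda$. Part 1 gives $\ell\le C\lambda\log(1+x)$. Since $\log(1+x)\le\sqrt x$,
$$\phi\big(\lambda\log(1+x)\big)\le\frac{\lambda\log(1+x)}{\log(1+\sqrt x)}\le2\lambda .$$
In both cases $1+\phi(\ell)\le C\lambda$.

**Part 2, upper bound.** For an integer $j\ge1$, Gaussian space has
$$N(j)=\binom{n+j}j\ge\max\{(1+n/j)^j,\ (1+j/n)^n\}.$$
If $\ell\le n/2$, then $\phi(\ell)\le\ell$, so $j=\lceil\phi(\ell)\rceil$ satisfies $(1+n/j)^j\ge k$. Thus
$$\lambda_k(\gamma^n)\le1+\phi(\ell)\ \text{ if }\ell\le n/2,\qquad \lambda_k(\gamma^n)\le nk^{1/n}\ \text{ for all }k.\tag{6}$$

For $\ell\ge n/2$, let $\mathbb H^n$ be hyperbolic space of curvature $-1/b^2$, where $b=\sqrt{n-1}$. Give it the potential $V=r^2$, where $r=d(o,\cdot)$. Then $\mathrm{Ric}=-g$ and $\nabla^2V\ge2g$, so $\mathrm{Ric}_V\ge g$. We claim that for all $k$,
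$$\sqrt{\lambda_k(\mathbb H^n)}\le\frac{\log k}{\sqrt{n-1}}+C\sqrt n.\tag{7}$$

Let $R=2b+\ell/b$. Since $\sinh(x+y)\ge e^y\sinh x$ for $x,y\ge0$, a maximal $2b$-separated set $\{x_j\}$ in $B_R(o)$ has cardinality at least
$$\mathrm{vol}\,B_R/\mathrm{vol}\,B_{2b}\ge e^{b(R-2b)}=k .$$
Put $v_j=(1-d(x_j,\cdot)/b)_+$. The unweighted average of $v_j^{2n}$ over $B_b(x_j)$ is at least $4^{-n}\,\mathrm{vol}\,B_{b/2}/\mathrm{vol}\,B_b\ge C^{-n}$. Hölder's inequality then gives $\int v_j^{2n-2}\,d\mathrm{vol}\le C\int v_j^{2n}\,d\mathrm{vol}$. So the unweighted Rayleigh quotient of $v_j^n$ is at most $Cn^2/b^2\le2Cn$.

The functions $e^{V/2}v_j^n$ live on disjoint open balls, on which $|\nabla V|/2\le R+b$. Their weighted Rayleigh quotients are therefore at most $(R+b+C\sqrt n)^2$. The min–max principle gives (7). For $\ell\ge n/2$ we conclude that $\lambda_k(\mathbb H^n)\le C\ell^2/n\le C\phi(\ell)$.

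**Part 3.** Let $k\ge2$ and fix $\theta\in(0,1)$. If $\lambda_k\le\theta\phi(\ell)$, the first entry of $\Psi$ gives $\ell\le(\theta+o(1))\ell$ as $n/\ell\to\infty$. This is impossible, so the claim follows from (6).

**Part 4.** If $\lambda_k\le n$, then $\ell\le Cn$ by Part 1, and Part 2 and (6) suffice. So let $\lambda=\lambda_k\ge n$.

By (F5) there is $x_0$ with $\int e^{d(x_0,\cdot)^2/9}d\mu\le e^{n/2}$. The entropy inequality and $\mathrm{LS}(1)$ give, for $i\le k$,
$$\int d(x_0,\cdot)^2u_i^2\,d\mu\le9\,(2\lambda+n/2).$$
Hence $U=\sum_{i\le k}u_i^2$ has integral at least $k/2$ over the ball of radius $7\sqrt\lambda$ about $x_0$.

By the Bishop–Gromov inequality for the unweighted volume, this ball can be partitioned into at most $(1+28\lambda/n)^n$ Borel sets $Q$ of diameter at most $2n/\sqrt\lambda$. Take $t=n/\lambda$ in (F4) and integrate over $y\in Q$. This gives $\mu(Q)(P_tf)^2\le e^{2n}\|f\|_{L^2(\mu)}^2$ on $Q$. Maximizing over $f\in\mathrm{span}(u_i)$ yields $\mu(Q)\,U\le e^{4n}$ on $Q$. Thus
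$$k/2\le e^{4n}(1+28\lambda/n)^n .$$
So $\lambda\ge c\,nk^{1/n}$, and (6) finishes the proof. ∎

## 5. Proof of Theorem B

### The upper bound

In this subsection constants may depend on $M$ and on the functions considered.

Since $\mathrm{Ric}_V\ge0$, the function $\Delta_V\,d(o,\cdot)$ is nonincreasing along minimizing geodesics from $o$. It is therefore bounded above, in the barrier sense, outside a small ball [WW]. Thus $h=(1+d(o,\cdot)^2)^{1/2}$ satisfies $\Delta_Vh\le C$ and $|\nabla h|\le1$. For $p\ge1$ and $C_p$ large, $(h+C_pt)^p$ is a supersolution of the heat equation. By (1),
$$\mathbb E_x\,h(X_{t\wedge\tau_\Omega})^p\le(h(x)+C_pt)^p .$$

Consequently, for $u\in\mathcal H_\alpha$, the local martingale $u(X_t)$ is a square-integrable martingale. In particular $P_tu=u$, and
$$Q_t(u):=\int u^2d\nu_{o,t}=u(o)^2+2\int_0^t\!\!\int|\nabla u|^2d\nu_{o,r}\,dr\le C(1+t)^{2\alpha}.$$

Fix a $k$-dimensional subspace of $\mathcal H_\alpha$ and a basis of it. For $t>0$ the form $Q_t$ is positive definite. In the spirit of [Li], put $G(t)=\frac1k\log\det Q_t$. This function is nondecreasing and locally absolutely continuous, and
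$$G(t)\le2\alpha\log t+C\qquad(t\ge1).\tag{8}$$

Fix $\tau>0$ and put $\beta=1+2\tau$. Given $t$, choose a basis $u_i$ that is orthonormal for $Q_t$ and orthogonal for $Q_{\beta t}$. Apply Proposition 5 in setting (H) to the metric $g/(2t)$, with $f_i=u_i$. For almost every $t$, we obtain (3) and (4) with
$$B=G(\beta t)-G(t),\qquad E=tG'(t).$$

Average over $t\in[1,R]$ with respect to $dt/(t\log R)$. By (8), as $R\to\infty$ the averages of $B$ and $E$ have upper limits at most $2\alpha\log\beta$ and $2\alpha$. The right sides of (3) and (4) are concave and nondecreasing in $(B,E)$. So (★) applies with $\lambda=2\alpha$, and
$$\log k\le\Psi(n,2\alpha).$$
The right side is at most a universal multiple of $\alpha\log(1+\sqrt{n/\alpha})$.

### Sharpness

The harmonic polynomials of degree at most $j$ on $\mathbb R^n$ span a space of dimension at least $\binom{n-1+j}{j}$. This gives the lower bound for $1\le\alpha\le C_0n$, for any fixed $C_0$. For larger $\alpha$ we proceed in two steps. Let $m=n-3\ge2$.

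*Step 1. For every $k$ there is a closed weighted manifold $Y^{n-1}$ with $\mathrm{Ric}_V\ge g$ and $\lambda_k(Y)\le\lambda_k(\mathbb H^m)+1$.*

Give $\mathbb H^m\times\mathbb R^3$ the potential $V=r^2+|y|^2/2$. It has $\mathrm{Ric}_V\ge g$ and nonpositive sectional curvature. For $R\ge1$ and $0<\sigma\le1/(2R+1)$, let
$$Y=\{r^2/R^2+|y|^2/\sigma^2=1\},$$
with the restricted metric and potential.

The defining function is convex. Its gradient has length at most $2/\sigma$ on $Y$, and its Hessian equals $2/\sigma^2$ in the $\mathbb R^3$ directions. So the principal curvatures $k_i$ are nonnegative, and at least two of them are at least $1/\sigma$. Let $\mathbf n$ be the outer unit normal. Since $|\nabla V|\le1/\sigma$ on $Y$, the Gauss equation gives
$$\mathrm{Ric}_V^Y\ge g+\mathrm{diag}\Big(k_i\Big(\sum_{j\ne i}k_j-\partial_{\mathbf n}V\Big)\Big)\ge g .$$

Now lift compactly supported test functions from $\mathbb H^m$ to $Y$. As $\sigma\to0$, their Rayleigh quotients converge to those for the weight $(1-r^2/R^2)e^{-r^2}$ on $\mathbb H^m$. Letting $R\to\infty$ and using min–max proves Step 1.

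*Step 2. Given such a $Y$, there is a complete $M^n$ with $\mathrm{Ric}_V\ge0$ and $\dim\mathcal H_{4\lambda}(M)\ge N_Y(\lambda)$ for all $\lambda>0$.*

Let $\psi(t)=1+\log(1+e^t)$. Then $0<\psi'<1$ and $0<\psi\psi''\le C\psi'$. For small $\epsilon$ put $A=1/(4\epsilon^2)$. On $M=\mathbb R\times Y$ set
$$g=dt^2+\epsilon^2\psi^2g_Y,\qquad V=V_Y-A\int_0^t\frac{ds}{\psi(s)} .$$
For $X$ tangent to $Y$, the warped product formulas give
$$\begin{aligned}
\mathrm{Ric}_V(\partial_t,\partial_t)&=A\psi'/\psi^2-(n-1)\psi''/\psi\ \ge\ (A-Cn)(\psi'/\psi)^2,\\
\mathrm{Ric}_V(\partial_t,X)&=-(\psi'/\psi)\,dV_Y(X),\\
\mathrm{Ric}_V(X,X)&\ge\big(1-\epsilon^2(\psi\psi''+(n-2)\psi'^2+A\psi')\big)|X|_Y^2\ \ge\ \tfrac12|X|_Y^2 .
\end{aligned}$$
As $dV_Y$ is bounded, $\mathrm{Ric}_V\ge0$ for small $\epsilon$.

Let $v$ be an eigenfunction on $Y$ with eigenvalue $\lambda$. The function $u=v\exp\big(\int_0^tz(s)\psi(s)^{-1}ds\big)$ is $\Delta_V$-harmonic if
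$$\psi z'=A(4\lambda-z)-z^2-(n-2)\psi'z .$$
The interval $[0,4\lambda]$ is forward invariant for this equation. Starting at times tending to $-\infty$ and passing to a limit gives a solution on all of $\mathbb R$ with values in this interval. Since $\psi\ge1+t$, we get $|u|\le C(1+|t|)^{4\lambda}$. These harmonic functions restrict to the eigenfunctions at $t=0$, so they are linearly independent. This proves Step 2.

By (7), for $\alpha\ge C_0n$ with $C_0$ large, there is $k\ge e^{c\sqrt{n\alpha}}$ with $\lambda_k(\mathbb H^m)+1\le\alpha/4$. The two steps then give $\dim\mathcal H_\alpha\ge k$. ∎

## 6. Proof of Theorem C

Write $Z_r$ for the $r$-neighborhood of a set $Z$.

**Proposition 6.** *Let $n\ge6$ and $\epsilon>0$. There are a smooth metric $g$ on $S^n$ with $\mathrm{Ric}\ge g$, a smooth map $F:S^n\to\mathbb R^3$, and $r_0>0$, such that the normalized volume $\bar\mu$ satisfies*
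$$\bar\mu\big((F^{-1}(x))_r\big)\le\epsilon r^3\qquad\text{for all }x\in\mathbb R^3\text{ and }r\le r_0 .$$

The construction starts from a four-dimensional base. Multiplying both its metric and its measure by $e^{2w}$ multiplies the measure of thin tubes around curves by $e^{-w}$. We make $w$ large along many lines while keeping the curvature bound, and then squeeze all fibers of $F$ towards these lines.

The conformal change is a time change as in [HS]. Small sphere fibers are used to realize weights in [HNW]. The squeezing is in the spirit of Guth's bend-and-cancel construction [Gu].

*Proof.* Let $q=n-4\ge2$. Write $z=(x,t)\in\mathbb R^3\times\mathbb R$ and $f(z)=\sqrt{(1-|z|^2)_+}$. On the open unit ball put $V=-q\log f$. Derivatives are Euclidean unless stated otherwise.

Fix a large integer $J$ and put $\delta=J^{-2}$. For $j=1,\dots,J$ define
$$D_j=\delta(\mathbb Z+j/J),\qquad C_j=D_j+\delta/2,\qquad\Sigma=\bigcup_j\,(C_j)^3\times\mathbb R .$$
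Thus $\Sigma$ is a locally finite union of vertical lines. Choose a smooth cutoff $0\le\zeta\le1$, compactly supported in the open unit ball, with $\zeta=1$ on $\{f\ge1/J\}$. Put $A=4+25\sup_{\mathrm{supp}\,\zeta}|\nabla V|^2$.

**Step 1: the conformal factor.** We construct a smooth $w\ge0$, supported in $\mathrm{supp}\,\zeta$, such that
$$-\Delta w\ge A|\nabla w|^2+A(e^{2w}-1)-\tfrac14,\qquad fe^{-w}\le1/J\ \text{ on }\Sigma.\tag{9}$$

For each line $\{p\}\times\mathbb R\subset\Sigma$ meeting the unit ball, put $G_p=(|x-p|^2+a^2)^{-1/4}$, where $a>0$. Direct calculation gives $-\Delta G_p\ge G_p^5/4$ and $|\nabla G_p|\le G_p^3/2$. Hence
$$-\Delta(\zeta^3G_p)\ge\tfrac14\zeta^3G_p^5-C\zeta^2G_p^3-C\zeta G_p\ge\tfrac18\zeta^3G_p^5-C' .$$
Here we used $\zeta^2G_p^3\le(\zeta^3G_p^5)^{3/5}$ and $\zeta G_p\le(\zeta^3G_p^5)^{1/5}$. So $G=\zeta^3\sum_pG_p$ satisfies $-\Delta G\ge cG^5-C$, with $c,C>0$ independent of $a$.

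Put $\xi=\theta G$ and $w=A^{-1}\log(1+\xi)$, where $\theta>0$. Then
$$-\Delta w-A|\nabla w|^2\ge\frac{c\theta^{-4}\xi^5-C\theta}{A(1+\xi)},\qquad A(e^{2w}-1)\le2\xi .$$
For small $\theta$, independent of $a$, the fraction is at least $2\xi-\frac14$ for all $\xi\ge0$. To see this, treat $\xi\le\frac1{16}$ and $\xi\ge\frac1{16}$ separately. Fix such a $\theta$. Then take $a$ so small that $w\ge\log J$ on $\Sigma\cap\{f\ge1/J\}$. This proves (9).

**Step 2: the metric.** For $0<\sigma<1$, consider the ellipsoid
$$\{|z|^2+|y|^2/\sigma^2=1\}\subset\mathbb R^4\times\mathbb R^{q+1},$$
which is diffeomorphic to $S^n$. Its second fundamental form is $h\,(|dz|^2+\sigma^{-2}|dy|^2)$, where $h=(|z|^2+|y|^2/\sigma^4)^{-1/2}\ge\sigma$. All principal curvatures are at least $h$, and at least $q$ of them equal $h/\sigma^2$. Its Ricci curvature is therefore at least $(q-1)h^2/\sigma^2\ge1$.

Replace the induced metric by
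$$g=e^{2w}(|dz|^2+\sigma^2df^2)+\sigma^2e^{-2\tilde V/q}g_{S^q},\qquad\tilde V=V+2w .$$
Off $\mathrm{supp}\,\zeta$ this equals the induced metric. So $g$ is smooth, and we only need to check its curvature over the compact set $\mathrm{supp}\,\zeta$.

There $g$ is a warped product, so its mixed Ricci terms vanish. As $\sigma\to0$, the Ricci curvature in the fiber directions is $(q-1)\sigma^{-2}e^{2\tilde V/q}+O(1)$, which tends to infinity uniformly. The horizontal Ricci tensor converges uniformly to
$$\mathcal R=\mathrm{Ric}_{\tilde g}+\nabla^2_{\tilde g}\tilde V-\tfrac1q\,d\tilde V\otimes d\tilde V,\qquad\tilde g=e^{2w}|dz|^2 .$$
In the four-dimensional conformal change formulas the Hessian of $w$ cancels, leaving
$$\mathrm{Ric}_{\tilde g}+\nabla^2_{\tilde g}\tilde V=\nabla^2V-(\Delta w-\langle\nabla V,\nabla w\rangle)|dz|^2-2\,dw\otimes dw-dw\otimes dV-dV\otimes dw .$$
Also $\nabla^2V-\frac1q\,dV\otimes dV=-q\nabla^2f/f\ge q\,|dz|^2$. Using $q\ge2$, the choice of $A$, and (9), we obtain
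$$\begin{aligned}\mathcal R&\ge\big(q-\Delta w-4|\nabla w|^2-5|\nabla V||\nabla w|\big)|dz|^2\\&\ge\big(q-\tfrac14-\Delta w-A|\nabla w|^2\big)|dz|^2\\&\ge\big(q-\tfrac12+A(e^{2w}-1)\big)|dz|^2\ \ge\ \tfrac32\,\tilde g .\end{aligned}$$
Thus $\mathrm{Ric}_g\ge g$ for small $\sigma$. Fix such a $\sigma$.

The projection $z:(S^n,g)\to(\mathbb R^4,\tilde g)$ is 1-Lipschitz. It sends $\bar\mu$ to the probability measure whose Lebesgue density is proportional to $e^{2w}f^{q-1}\sqrt{f^2+\sigma^2|z|^2}$. This expression lies between $f^q$ and $e^{2w}f$. Hence
$$z_*\bar\mu\le C_n\,e^{2w}f\,dz=C_n\,e^{-2w}f\,d\mathrm{vol}_{\tilde g},\tag{10}$$
where $C_n$ depends only on $n$.

**Step 3: the map.** By (9) and uniform continuity, there is $0<s<\delta/(2J)$ such that $fe^{-w}\le2/J$ within Euclidean distance $2s$ of $\Sigma$.

For each $j$, choose an increasing diffeomorphism $\varphi_j$ of $\mathbb R$ that fixes $D_j$ pointwise and sends every point at distance at least $s$ from $D_j$ to within $s$ of $C_j$. Then $|\varphi_j(u)-u|\le\delta$ for all $u$.

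Divide $[-1,1]$ into $J$ equal intervals $I_j$. Choose smooth $\chi_j:\mathbb R\to[0,1]$, supported in $I_j$, with total variation $2$, and equal to $1$ on all of $I_j$ except a set of length $\delta$. Put
$$\varphi(u,t)=u+\sum_j\chi_j(t)(\varphi_j(u)-u),$$
$$\Phi(x,t)=(\varphi(x_1,t),\varphi(x_2,t),\varphi(x_3,t),t).$$
Then $\Phi$ is a diffeomorphism of $\mathbb R^4$. Let $F$ consist of the first three coordinates of $\Phi^{-1}\circ z$. The fiber $F^{-1}(x)$ projects into the arc $\Gamma_x=\Phi(\{x\}\times[-1,1])$.

The total horizontal variation of $\Gamma_x$ is at most $6J\delta=6/J$. Each coordinate $x_i$ is within $s$ of at most one grid $D_j$. Therefore $\Phi(x,t)$ is within $2s$ of $\Sigma$, except for $t$ in at most three of the intervals $I_j$ and in a further set of length $J\delta$. The exceptional times have total length at most $7/J$. Since $fe^{-w}\le1$ everywhere,
$$\int_{\Gamma_x}fe^{-w}\,|dz|\le\frac6J+\frac7J+2\cdot\frac2J=\frac{17}J .$$

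The set $(F^{-1}(x))_r$ projects into the $\tilde g$-neighborhood of $\Gamma_x$ of radius $r$. The $\tilde g$-length element is $e^w|dz|$. So (10) and the tube formula give, as $r\to0$,
$$\bar\mu\big((F^{-1}(x))_r\big)\le C_n\frac{4\pi}3r^3\Big(\int_{\Gamma_x}fe^{-w}|dz|+o(1)\Big).$$
The error is uniform in $x$, because the arcs $\Gamma_x$ with $x\in F(S^n)$ form a compact smooth family. Choosing $J>100\,C_n/\epsilon$ at the start proves the proposition. ∎

*Proof of Theorem C.* Gromov's Gaussian waist theorem [Gr; see also Kl] states that for $3\le N<\infty$, every continuous map $\mathbb R^N\to\mathbb R^3$ has a fiber $Z$ with $\gamma^N(Z_r)\ge\gamma^3(B_r)$ for all $r>0$.

Take $g$ and $F$ from Proposition 6. Suppose $T$ is $L$-Lipschitz and $T_*\gamma^N=\bar\mu$. By adding dummy coordinates we may assume $N\ge3$. Apply the waist theorem to $F\circ T$. The map $T$ sends $Z_{r/L}$ into the $r$-neighborhood of a fiber of $F$. Hence $\gamma^3(B_{r/L})\le\epsilon r^3$ for small $r$, and so
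$$L\ge c\,\epsilon^{-1/3}.$$

For the round $S^n$ as source, use the spherical waist theorem [Gr, Me]. It has the same statement, with $\gamma^3(B_r)$ replaced by the normalized measure of the $r$-neighborhood of an equatorial $S^{n-3}$. It gives $L\ge c_n\epsilon^{-1/3}$.

Finally let $N=\infty$. Here $T:\mathbb R^{\mathbb N}\to S^n$ is measurable, and for each $h\in\ell^2$ we have $d(T(\omega+h),T(\omega))\le L|h|$ for almost every $\omega$. Freeze all coordinates after the $m$-th. By Fubini's theorem, the resulting map almost surely has an $L$-Lipschitz version on $\mathbb R^m$. Let $\bar\mu_m$ be its law under $\gamma^m$.

By reverse martingale convergence and the zero–one law, $\bar\mu_m\to\bar\mu$ weakly almost surely, hence in the Prokhorov metric. By the finite-dimensional argument, for each $m$ some fiber of $F$ has an $(r/2)$-neighborhood of $\bar\mu_m$-measure at least $\gamma^3(B_{r/(2L)})$. Letting $m\to\infty$ gives $\gamma^3(B_{r/(2L)})\le\epsilon r^3$ for $r\le r_0$. So again $L\ge c\,\epsilon^{-1/3}$.

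Rescaling $g$ to $g/(n-1)$ gives $\mathrm{Ric}\ge n-1$ and changes Lipschitz constants by the factor $\sqrt{n-1}$. Since $\epsilon$ is arbitrary, the theorem follows. ∎

**What remains open.** For fixed $n$, Theorem A(1) and (7) place $\inf_M\lambda_k/(\log k)^2$ asymptotically between $1/(4n)$ and $1/(n-1)$. We do not determine the exact constant. We also do not settle the sharpness of Theorem B for $n\le4$, or Theorem C for $n=3,4,5$.
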